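\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Fractional heavy-ball method and the optimal rate of acceleration\\ under relative gradient errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient descent keeps its rate when every gradient carries an adversarial relative error of size $\sin\theta<1$. Known accelerated rates require the error to vanish as the problem gets harder. We show that acceleration is possible for every fixed $\theta<\pi/2$ and determine its extent. For nonconvex functions with Lipschitz gradients and $\nu$-H\"older Hessians, the dimension-free complexity of finding an $\eps$-stationary point is, up to logarithmic factors,
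\[
\eps^{-2+(1-\beta)\frac{\nu}{1+\nu}},\qquad \beta=\frac{\pi}{2(\pi-\theta)} .
\]
The upper bound is attained by a deterministic heavy-ball method with power-law memory that needs neither $\nu$ nor the H\"older constant. The lower bound holds for all randomized algorithms, even with exact function values. For quadratics with condition number $\kappa$, the optimal dependence is $\kappa^{\beta}$ up to logarithms. For all smooth strongly convex functions and every $\theta<\pi/2$, we obtain $O(\kappa^{p}\log\eps^{-1})$ with $p<1$.
\end{abstract}

\noindent\textbf{Keywords:} Heavy-ball method, Inexact gradient, Worst-case complexity, Lower bound, H\"older continuity

\noindent\textbf{MSC2020:} 90C26, 90C25, 90C60, 65K05

\section{Introduction}
We consider the problem
\[
\min_{x\in\R^d} f(x),
\]
where $f$ is twice differentiable and $f(x_{\rm init})-\inf f\le\Delta$. The goal is an $\eps$-stationary point, that is, a point with $\|\nabla f(x)\|\le\eps$.

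\begin{assumption}\label{a:lip}
The gradient $\nabla f$ is $L$-Lipschitz.
\end{assumption}

\begin{definition}
For $\nu\in[0,1]$, let
\[
H_\nu=\sup_{x\ne y}\frac{\|\nabla^2f(x)-\nabla^2f(y)\|}{\|x-y\|^\nu},\qquad \mu_\nu=(H_\nu\eps^\nu)^{\frac1{1+\nu}} .
\]
\end{definition}
These numbers may be infinite, but $\mu_0=H_0\le 2L$.

Gradient descent needs $O(\eps^{-2})$ gradients. Marumo and Takeda \cite{MT} showed that a restarted heavy-ball method needs only $O(\eps^{-\frac{4+3\nu}{2+2\nu}})$, simultaneously for every $\nu$ with $H_\nu<\infty$. At $\nu=1$ this is the rate $\eps^{-7/4}$ of \cite{CDHS17,LL}, which is now known to be optimal \cite{Zhou,ZhangEtAl,ZSS}.

These improvements assume exact gradients, whereas gradient descent needs only a descent direction. Its bound holds under the following classical error model \cite{Polyak,Carter}.

\begin{assumption}\label{a:oracle}
For a fixed $\theta\in(0,\pi/2)$, an oracle call at $x$ returns $f(x)$ and a vector $\tilde g$ with
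\[
\|\tilde g-\nabla f(x)\|\le\sin\theta\,\|\nabla f(x)\| .
\]
The error may be biased and may depend on all earlier calls.
\end{assumption}

The model covers rounding to a few significant bits, keeping a fixed fraction of the largest coordinates, and multiplication by a varying, suitably scaled preconditioner of bounded condition number. It also covers any direction within angle $\theta$ of the gradient, provided the directional derivative is available: take the projection of the gradient onto that direction.

Momentum is generally thought to amplify such errors. This leads to two questions.
\begin{description}
\item[Question 1.] Can any method improve on the exponent of gradient descent when $\theta$ is a constant, independent of the accuracy and of the conditioning?
\item[Question 2.] If so, what is the best exponent as a function of $\theta$?
\end{description}
Our answers are expressed through
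\[
\beta=\frac{\pi}{2(\pi-\theta)}\in\Bigl(\frac12,1\Bigr).
\]
\begin{itemize}
\item A deterministic method finds an $\eps$-stationary point in
\begin{equation}\label{e:main}
\frac{\Delta L^\beta\mu_\nu^{1-\beta}}{\eps^2}
=\Delta L^\beta H_\nu^{\frac{1-\beta}{1+\nu}}\eps^{-2+(1-\beta)\frac\nu{1+\nu}}
\end{equation}
oracle calls, up to a polylogarithmic factor (Theorem~\ref{t:upper}). It uses neither $\nu$ nor $H_\nu$. For $\nu>0$ it beats $\eps^{-2}$ at every angle, which answers Question~1.
\item Every randomized algorithm needs a constant multiple of \eqref{e:main} calls in high dimension (Theorem~\ref{t:lower}). This answers Question~2. For example, with a Lipschitz Hessian and errors of $50\%$, the optimal exponent is $9/5$. The exponent of \cite{MT} is the limit as $\theta\to0$.
\item For strongly convex quadratics, the optimal power of the condition number is $\beta$ (Corollary~\ref{c:quad}). For general smooth strongly convex functions, every power above $2\pi/(3\pi-2\theta)$ is attainable, and this threshold is below $1$ (Theorem~\ref{t:convex}).
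\end{itemize}

The method comes from the following observation. Gradient descent sums the gradients once, and the frictionless heavy ball of \cite{MT} sums them twice. We sum them $\gamma$ times, with $1<\gamma<2$. The generating function $(1-z)^{-\gamma}$ of this operation stays at angle $\pi(1-\gamma/2)$ from the negative real axis. Errors cannot sustain themselves when this angle exceeds $\theta$, that is, when $1/\gamma>\beta$. A minimax argument turns any failure of this stability estimate into a decrease of $f$. The same generating function yields the hard instance.

\paragraph{Notation.}
Norms of vectors are Euclidean and norms of matrices are operator norms. We write $\alpha=\sin\theta$. For a vector $v$, the vector $v_{>j}$ keeps the coordinates after the $j$th and sets the others to zero, and similarly for $v_{\ge j}$, $v_{\le j}$ and $v_{<j}$. A sequence $(u_i)$ has generating function $\hat u(z)=\sum_iu_iz^i$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\theta$.

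\section{Related work}

\paragraph{Complexity with exact gradients.}
Rates of order $\eps^{-7/4}$ were obtained in \cite{CDHS17}, freed of logarithms in \cite{LL}, and extended to H\"older Hessians in \cite{MT}. Zhou \cite{Zhou} closed the gap to the lower bound of \cite{CDHS2} for deterministic methods. Randomized methods are treated in \cite{ZhangEtAl,ZSS}.

\paragraph{Inexact gradients.}
Descent methods under Assumption~\ref{a:oracle} are analyzed in \cite{Polyak,Carter,dKGT}. Momentum methods for strongly convex problems are studied in this model in \cite{LRP,Cyrus,Gannot,Kornilov}. The known guarantees retain the rate $\sqrt\kappa$ for errors $\alpha=O(\kappa^{-1/2})$. To our knowledge, no power of $\kappa$ below $1$ was known for constant $\alpha$, and no dimension-free nonconvex exponent below $2$. Table~\ref{tab} compares the bounds. The error accumulation proved in \cite{DGN} concerns a different, additive oracle.

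\begin{table}[ht]
\centering
\caption{Exponents of $1/\eps$ (first row) and of $\kappa$ (other rows).}\label{tab}
\begin{tabular}{lccc}\toprule
Class & Exact gradients & Fixed $\theta$, known & Fixed $\theta$, this work\\\midrule
Nonconvex, $\nu$-H\"older Hessian & $\frac{4+3\nu}{2+2\nu}$ & $2$ & $2-\frac{(1-\beta)\nu}{1+\nu}$ (optimal)\\[3pt]
Strongly convex quadratic & $\frac12$ & $1$ & $\beta$ (optimal)\\[3pt]
Smooth strongly convex & $\frac12$ & $1$ & in $[\beta,\frac{2\pi}{3\pi-2\theta}]$\\\bottomrule
\end{tabular}
\end{table}

\paragraph{Power-law memory.}
That a fractional integrator has a phase margin independent of the gain goes back to Bode \cite{Bode}. Fractional dynamics were used to accelerate linear inverse problems in \cite{ZH}. The closest algorithm is Yarotsky's corner gradient descent \cite{Yarotsky}, which accelerates stochastic gradient descent on quadratics with power-law spectra under unbiased sampling noise. Our proof for convex functions uses a multiplier of Zames--Falb type \cite{ZF}, a tool brought to optimization in \cite{LRP}.

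\paragraph{Lower bounds.}
Chaining blocks and hiding them by a random rotation are standard devices \cite{CDHS1,CDHS2,Zhou,WS}. The link between complex spectra and the speed of Krylov methods is also classical \cite{DTT}. We use it to build functions that become zero-chains after a relative change of their gradients.

\section{Preliminary results}
The algorithms work with the rescaled answer $g=\tilde g/\cos^2\theta$.

\begin{lemma}\label{l:rescale}
For any vectors $g,u$, we have $\|g\cos^2\theta-u\|\le\alpha\|u\|$ if and only if $\|g-u\|\le\alpha\|g\|$.
\end{lemma}
\begin{proof}
Both are equivalent to $(1-\alpha^2)\|g\|^2-2\ip gu+\|u\|^2\le0$.
\end{proof}
Thus every rescaled answer satisfies
\begin{equation}\label{e:oracle}
\|g-\nabla f(x)\|\le\alpha\|g\|,\qquad\text{and hence}\qquad\|\nabla f(x)\|\le2\|g\|.
\end{equation}
The first inequality is preserved by projection onto any subspace that contains $g$.

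For $1<\gamma<2$, use principal branches to define
\[
(1-z)^{-\gamma}=\sum_{j\ge0}a_jz^j,\qquad M(z)=-\frac{(1-z)^\gamma}{z}.
\]
For $j\ge1$ we have $0<a_j=\prod_{i=1}^j(1+\frac{\gamma-1}i)\le e\,j^{\gamma-1}$.

\begin{lemma}\label{l:symbol}
Let $\varphi=\pi(1-\gamma/2)\in(0,\pi/2)$.
\begin{enumerate}
\item[(a)] If $|w|<1$ and $0\le t\le1$, then $|1-t+t(1-w)^{-\gamma}|\ge(1-t)\sin\varphi$.
\item[(b)] If $z=e^{\mathrm i\omega}$ with $0<\omega<2\pi$, then
\[
(1-z)^\gamma=|1-z|^\gamma e^{-\mathrm i\gamma(\pi-\omega)/2},\qquad M(z)=|1-z|^\gamma e^{\mathrm i(1-\gamma/2)(\pi-\omega)}.
\]
In particular, $|\arg M(z)|\le\varphi$.
\item[(c)] $M(z)=(1-z^{-1})+\sum_{j\ge2}c_j(1-z^{j-1})$ with summable coefficients $c_j\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The number $t(1-w)^{-\gamma}$ lies in the sector $|\arg|\le\pi-\varphi$. The distance from $-(1-t)$ to this sector is $(1-t)\sin\varphi$.
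(b) Use $1-z=2\sin(\omega/2)e^{\mathrm i(\omega-\pi)/2}$.
(c) The binomial series is $(1-z)^\gamma=1-\gamma z+\sum_{j\ge2}c_jz^j$, with $c_j\ge0$ and $\sum c_j=\gamma-1$.
\end{proof}

\section{Algorithm}
Fix a margin $0<\eta\le\eta_0:=\min\{\frac14,\frac12(\frac\pi2-\theta)\}$ and set
\[
\gamma=2-\frac{2(\theta+\eta)}\pi,\qquad P=C_0\eta^{-4},\qquad\ell=PL,
\]
where $C_0$ is a sufficiently large constant depending only on $\theta$. Then $1<\gamma<2$ and $1/\gamma\le\beta+\eta$.

The method runs in \emph{epochs}. An epoch has a base point $x$, an estimate $\mu$ of $\mu_\nu$, and a radius $r=\eps/(P\mu)$. It consists of \emph{stages} with memory lengths $k=4,8,16,\dots$.

\subsection{Update of solutions}
For memory length $k$, put $h_j=a_j(1-2/k)^j/\ell$ and
\[
K(z)=\sum_{j\ge1}h_jz^j=\frac{(1-(1-2/k)z)^{-\gamma}-1}{\ell},\qquad
\lambda_k=\frac1{K(1)}=\frac{\ell}{(k/2)^\gamma-1}.
\]
Since $k\ge4$,
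\begin{equation}\label{e:lambda}
\ell k^{-\gamma}\le\lambda_k\le2\ell(k/2)^{-\gamma}\le8\ell k^{-\gamma},\qquad\lambda_{2k}\le\lambda_k\le8\lambda_{2k}.
\end{equation}
A stage starts from an offset $y_0$. With $g_i$ the rescaled answer at $x+y_i$, it sets
\begin{equation}\label{e:update}
y_i=y_0-\sum_{j=1}^ih_j\,(g_{i-j}+\lambda_ky_0).
\end{equation}
If the iteration settles, then $g=-\lambda_ky$. Each stage therefore approximates a proximal step from $x$, and the previous stage supplies a warm start.

\subsection{Restart mechanism}
When the stages end, let $V$ be the span of the answers $g$ received in the epoch. All offsets lie in $V$. Let $\mathcal C$ be the set of pairs $(b,B)$, with $b\in V$ and $B$ a symmetric operator on $V$, such that $\|B\|\le L$ and
\begin{equation}\label{e:consistent}
\|g-b-By\|\le\alpha\|g\|+\mu r
\end{equation}
for every queried offset $y$ and its answer $g$. This is the set of quadratic models consistent with the data. It is convex, and it is compact because $y=0$ is queried.

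If $\mathcal C\ne\emptyset$, let $(\bar y,Y)$, with $\bar y\in V$ and $Y$ symmetric on $V$, solve the convex problem
\begin{equation}\label{e:sdp}
\min_{Y\succeq\bar y\bar y^\top,\ \tr Y\le r^2}\ \ \max_{(b,B)\in\mathcal C}\ \ip b{\bar y}+\tfrac12\tr(BY).
\end{equation}
Let $(v_j)$ be an orthonormal eigenbasis of $\Sigma=Y-\bar y\bar y^\top$. The \emph{trial offsets} are the $2\dim V$ vectors $\bar y\pm\sqrt{\tr\Sigma}\,v_j$. If $\mathcal C=\emptyset$, there are none. Problem \eqref{e:sdp} needs no oracle calls, and its size depends only on the length of the epoch.

\medskip
\noindent\fbox{\parbox{0.96\linewidth}{
\textbf{Algorithm 1} (Fractional heavy-ball method). Input: $x_{\rm init},L,\theta,\eps,\eta$.

Set $x\gets x_{\rm init}$ and $\mu\gets2L$. Repeat the following epoch.
\begin{enumerate}
\item Set $r\gets\eps/(P\mu)$ and $y_0\gets0$.
\item For $k=4,8,16,\dots$ with $(k/4)^\gamma\le2L/\mu$, set $N=k\lceil\log_2P\rceil$ and run a stage:
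\begin{enumerate}
\item For $i=0,\dots,N-1$: obtain $g_i$ at $x+y_i$. If $\|g_i\|\le\eps/2$, return $x+y_i$. Otherwise compute $y_{i+1}$ by \eqref{e:update}, and go to Step 3 if $\|y_{i+1}\|>r$.
\item Set $y_0\gets y_i$, where $i$ minimizes $\|g_i\|$ over $N-k\le i<N$.
\end{enumerate}
\item If a trial offset $y$ has $f(x+y)\le f(x)-\mu r^2$, set $x\gets x+y$ and $\mu\gets\mu/2$, and call the epoch \emph{successful}. Otherwise set $\mu\gets2\mu$.
\end{enumerate}}}
\medskip

By \eqref{e:oracle}, any returned point is $\eps$-stationary.

\section{Complexity analysis}

\subsection{Upper bound on gradient norm}
We first analyze one stage on a convex quadratic model. This is the step that fixes the exponent.

\begin{lemma}\label{l:stage}
Consider a stage, and write $\lambda=\lambda_k$ and $R=1+1/k$. Suppose that $0\preceq A\preceq11L\,I$ and that, for $0\le i\le n$,
\[
g_i=b+Ay_i+e_i,\qquad\|e_i\|\le\alpha\|g_i\|+\zeta .
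\]
Define
\[
D=\|\lambda(A+\lambda I)^{-1}b\|+\zeta,\quad E=\|b+Ay_0\|+\lambda\|y_0\|,\quad
G_n=\Bigl(\frac1k\sum_{i=0}^nR^{2(i-n)}\|g_i\|^2\Bigr)^{1/2}.
\]
Then
\[
G_n+\lambda\|y_{n+1}\|\le\frac C\eta\,(D+R^{-n}E),
\]
where $C$ does not depend on $C_0$ once $C_0$ is large enough.
\end{lemma}
\begin{proof}
For $|z|\le R$ we have $|(1-2/k)z|\le1-1/k$. Apply Lemma~\ref{l:symbol}(a) with $t\ell$ an eigenvalue of $A$, so that $t\le11/P$. It shows that $S(z)=(I+K(z)A)^{-1}$ is analytic near this disc and that
\[
\|S(z)\|\le1/s,\qquad s:=(1-11/P)\sin(\theta+\eta)\ge\alpha+c\eta .
\]
Put $p=b+(A+\lambda I)y_0$, so that $\|p\|\le E$. Modulo $z^{n+1}$, the update \eqref{e:update} gives
\[
(I+KA)\Bigl(\hat g+\frac{\lambda y_0}{1-z}\Bigr)=\frac p{1-z}+\hat e .
\]
Since $S(1)=\lambda(A+\lambda I)^{-1}$, we have $S(1)p=S(1)b+\lambda y_0$. Hence
\begin{equation}\label{e:three}
\hat g=\frac{S(1)b}{1-z}+\frac{S(z)-S(1)}{1-z}\,p+S(z)\hat e\pmod{z^{n+1}} .
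\end{equation}
We measure the three terms in the weighted norm that defines $G_n$.
\begin{itemize}
\item A constant unit sequence has norm at most $1$, so the first term has norm at most $\|S(1)b\|$.
\item The second term is analytic on $|z|\le R$. The mean of $|1-z|^{-2}$ over $|z|=R$ is $1/(R^2-1)\le k/2$. By Parseval's identity its norm is at most $\sqrt2R^{-n}E/s$.
\item Set $e_i=0$ for $i>n$. By Parseval's identity on the same circle, the third term has norm at most $(\alpha G_n+\zeta)/s$.
\end{itemize}
Therefore $(s-\alpha)G_n\le D+\sqrt2R^{-n}E$, which is the bound on $G_n$.

Next, $\lambda\sum_jh_j=1$ turns \eqref{e:update} into
\[
y_{n+1}=\lambda y_0\sum_{j>n+1}h_j-\sum_{j=1}^{n+1}h_jg_{n+1-j}.
\]
By \eqref{e:lambda}, $\sum_{j>n+1}h_j\le R^{-n}K(R)\le R^{-n}k^\gamma/\ell\le8R^{-n}/\lambda$. Also
\[
k\sum_jh_j^2R^{2j}\le\frac{e^2k}{\ell^2}\sum_jj^{2\gamma-2}e^{-2j/k}\le\frac{Ck^{2\gamma}}{\ell^2}\le\frac C{\lambda^2}.
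\]
The Cauchy--Schwarz inequality now gives $\lambda\|y_{n+1}\|\le8R^{-n}E+CG_n$.
\end{proof}

Suppose the hypotheses hold for a complete stage, and let $i$ be the index chosen in Step 2(b). Since $2\le R^k\le e$, we have $\|g_i\|\le eG_{N-1}$ and $R^{-N}\le1/P$. Moreover $\|b+Ay_i\|\le2\|g_i\|+\zeta$. Applying the lemma with $n=N-1$ and with $n=i-1$ yields
\begin{equation}\label{e:end}
\|g_i\|+\|b+Ay_i\|+\lambda\|y_i\|\le\frac{C_1}\eta\Bigl(D+\frac EP\Bigr),
\end{equation}
with $C_1\ge1$ independent of $C_0$.

\subsection{Objective decrease for one epoch}
The true Hessian may be indefinite, and the oracle may hide its negative curvature. The next lemma avoids having to locate that curvature.

\begin{lemma}\label{l:models}
Suppose that an epoch with $\mu\le2L$ reaches Step 3. Then every $(b,B)\in\mathcal C$ satisfies
\[
\min_{y\in V,\ \|y\|\le r}q(y)\le-2\mu r^2,\qquad\text{where }q(y)=\ip by+\tfrac12\ip y{By}.
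\]
\end{lemma}
\begin{proof}
Suppose instead that $q>-2\mu r^2$ on the ball. Averaging $q(y)$ and $q(-y)$ gives $B\succeq-4\mu I$. So $A=B+5\mu I$ satisfies $\mu I\preceq A\preceq11L\,I$.

The convex function $q(y)+\frac52\mu\|y\|^2$ vanishes at $0$ and is positive on the sphere of radius $r$. Its minimizer thus lies in the ball, which gives
\[
\ip b{A^{-1}b}\le4\mu r^2 .
\]
By \eqref{e:consistent}, Lemma~\ref{l:stage} applies on $V$ to all queries of each stage, with $\zeta=6\mu r$.

By \eqref{e:lambda} and the range of $k$, every stage has $\lambda_k\ge P\mu/32\ge\mu$, and the last scheduled stage has $\lambda_k\le P\mu$. Using $\lambda^2/(a+\lambda)^2\le\lambda/(4a)$ for $a>0$, we get
\[
D\le\sqrt{\lambda_k\mu}\,r+6\mu r\le7\sqrt{\lambda_k\mu}\,r .
\]

We claim that each stage starts with
\begin{equation}\label{e:inv}
E\le\frac{24C_1}\eta\sqrt{\lambda_k\mu}\,r .
\end{equation}
In the first stage, $E=\|b\|\le\sqrt{44L\mu}\,r$ and $\lambda_4\ge\ell/3\ge L$, so \eqref{e:inv} holds. Given \eqref{e:inv}, Lemma~\ref{l:stage} shows that every offset computed in the stage satisfies
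\[
\|y_{n+1}\|\le C\eta^{-2}\sqrt{\mu/\lambda_k}\;r\le C\eta^{-2}\sqrt{32/P}\;r\le r
\]
when $C_0$ is large. So the stage is completed. If also $P\ge24C_1/\eta$, the right-hand side of \eqref{e:end} is at most $(8C_1/\eta)\sqrt{\lambda_k\mu}\,r$. Since $\lambda_{2k}\le\lambda_k\le8\lambda_{2k}$, this proves \eqref{e:inv} for the next stage.

In the last stage, \eqref{e:end} gives
\[
\|g_i\|\le\frac{8C_1}\eta\sqrt P\,\mu r=\frac{8C_1\eps}{\eta\sqrt P}\le\frac\eps2 .
\]
The algorithm would then have returned before Step 3, a contradiction.
\end{proof}

\begin{lemma}\label{l:decrease}
If $\mu_\nu\le\mu\le2L$ for some $\nu\in[0,1]$, then the epoch either returns a point or is successful.
\end{lemma}
\begin{proof}
For $\|y\|\le2r\le\eps/\mu$ we have $H_\nu\|y\|^\nu\le\mu$. On this ball, the second-order Taylor model at $x$ therefore has gradient error at most $\mu\|y\|$ and value error at most $\mu\|y\|^2/2$. Let $(b,B)$ be the restriction of that model to $V$. Projecting \eqref{e:oracle} onto $V$ shows that $(b,B)\in\mathcal C$.

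Suppose Step 3 is reached. The objective of \eqref{e:sdp} is bilinear, and both feasible sets are compact and convex. Every pair $(y,yy^\top)$ with $\|y\|\le r$ is feasible. By Lemma~\ref{l:models} and the minimax theorem, the value of \eqref{e:sdp} is at most $-2\mu r^2$.

Give each of the offsets $\bar y\pm\sqrt{\tr\Sigma}\,v_j$ the probability $\ip{v_j}{\Sigma v_j}/(2\tr\Sigma)$. (If $\Sigma=0$, all trial offsets equal $\bar y$.) This distribution has mean $\bar y$ and second moment $Y$. Hence some trial offset has $q(y)\le-2\mu r^2$. Every trial offset has $\|y\|^2\le2\tr Y\le2r^2$. So $f(x+y)\le f(x)-2\mu r^2+\mu r^2$.
\end{proof}

\subsection{Complexity bound}

\begin{theorem}\label{t:upper}
Let Assumptions~\ref{a:lip} and \ref{a:oracle} hold. For every $\nu\in[0,1]$ with $0<\mu_\nu\le2L$, Algorithm~1 returns an $\eps$-stationary point after at most
\[
C\eta^{-9}\Bigl(1+\frac{\Delta\mu_\nu}{\eps^2}\Bigr)\Bigl(\frac L{\mu_\nu}\Bigr)^{\beta+\eta}
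\]
oracle calls. In particular, take $\eta=1/\log(1/\eps)$. For fixed $\Delta,L,H_\nu$ and $\eps\to0$, the number of calls is at most \eqref{e:main} times $O(\log^9\eps^{-1})$.
\end{theorem}
\begin{proof}
Lemma~\ref{l:decrease} with $\nu=0$ shows that $\mu$ never exceeds $2L$. Including the trial offsets, an epoch makes at most
\[
w(\mu)=C(L/\mu)^{1/\gamma}\log P
\]
calls. We divide the epochs into three groups.

\emph{Successful epochs with $\mu\le2\mu_\nu$.} Each decreases $f$ by at least $\mu r^2=\eps^2/(P^2\mu)$. The product $\mu\,w(\mu)$ increases with $\mu$. So their total cost is at most $2P^2\Delta\mu_\nu w(\mu_\nu)/\eps^2$.

\emph{Successful epochs with $\mu>2\mu_\nu$.} By Lemma~\ref{l:decrease}, $\mu$ is doubled only when $\mu<\mu_\nu$. Each value above $2\mu_\nu$ therefore occurs at most once. The costs form a geometric series with sum at most $Cw(\mu_\nu)$.

\emph{Other epochs.} Match an unsuccessful or final epoch at $\mu<2L$ with the latest earlier successful epoch at $2\mu$. This matching is injective, and $w(\mu)\le2w(2\mu)$. A final epoch at $\mu=2L$ costs at most $w(\mu_\nu)$.

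Adding these bounds and using $P^2\log P\le C\eta^{-9}$ and $1/\gamma\le\beta+\eta$ proves the first claim. For the second, note that $(L/\mu_\nu)^\eta=O(1)$.
\end{proof}

\section{Lower bound}
In this section $x_{\rm init}=0$, and the constants $c$ and $C$ are absolute.

\begin{theorem}\label{t:lower}
Let $\theta\in(0,\pi/2)$, $\nu\in[0,1]$ and $\Delta,L,H,\eps>0$. Put $\mu=(H\eps^\nu)^{1/(1+\nu)}$, and suppose that $C\eps^2/\Delta\le\mu\le2L$. In every sufficiently large dimension, consider a randomized algorithm that makes at most
\[
c\,\Delta L^\beta\mu^{1-\beta}\eps^{-2}
\]
calls. There are a $C^\infty$ function with $L$-Lipschitz gradient, $H_\nu\le H$ and $f(0)-\inf f\le\Delta$, and an oracle satisfying Assumption~\ref{a:oracle}, for which the output is $\eps$-stationary with probability at most $1/10$.
\end{theorem}

\subsection{Chains under relative errors}
Call $F:\R^N\to\R$ a \emph{$\varphi$-chain} if, for every $0\le j<N$ and every $u$ with $u_{>j}=0$,
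\[
\|(\nabla F(u))_{>j+1}\|\le\sin\varphi\,\|\nabla F(u)\| .
\]
By truncating the gradient of a chain, an oracle can reveal at most one new coordinate per call. The next lemma, proved in Appendix~\ref{app}, makes this precise.

\begin{lemma}\label{l:rotate}
Let $0<\varphi<\theta$, and let $F$ be a $\varphi$-chain with Lipschitz gradient. Suppose that $\|u\|-\|\nabla F(u)\|$ is bounded above, and that $\|\nabla F(u)\|>1$ whenever $|u_N|<1$. For $U\in\R^{d\times N}$ with orthonormal columns, let
\[
f_U(x)=F(U^\top x)+\tfrac12\|x-UU^\top x\|^2 .
\]
If $d$ is large enough, then for every randomized algorithm with fewer than $N$ calls there are $U$ and an oracle satisfying Assumption~\ref{a:oracle} such that the output has $\|\nabla f_U\|>1$ with probability at least $9/10$.
\end{lemma}

The exponent $\beta$ comes from the following quadratic block.

\begin{lemma}\label{l:block}
Let $\varphi\in(0,\pi/2)$ and $\gamma=2-2\varphi/\pi$, and let $k\ge2$ and $n\ge1$ be integers. There are a symmetric matrix $A$ and a vector $\xi\in\R^{n+1}$ such that
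\[
I\preceq A\preceq5k^\gamma I,\qquad\xi_{n+1}=3,\qquad\|A\xi\|\le C4^{n/k},
\]
and, for $0\le j\le n$ and $v\in\spn(\xi,e_1,\dots,e_j)$,
\begin{equation}\label{e:chain}
\|(Av)_{>j+1}\|\le\sin\varphi\,\|Av\| .
\end{equation}
\end{lemma}
\begin{proof}
We work in the real Hilbert space of square-integrable functions on the unit circle with real Fourier coefficients. Let $\rho=1-1/k$, and define
\[
m(z)=1+\rho k^\gamma M(z),\qquad\xi(z)=\frac{k^{-5/2}}{(z-\rho)(1-\rho z)^2}.
\]
On the circle, Lemma~\ref{l:symbol}(b) gives
\[
1\le\re m\le5k^\gamma,\qquad|\im m|\le\sin\varphi\,|m|,\qquad|m|\le(1+k|1-z|)^2 .
\]
There we also have $|z-\rho|=|1-\rho z|\ge\frac12(k^{-1}+|1-z|)$. Hence $|m\xi|\le8\sqrt k/(1+k|1-z|)$, and $\|m\xi\|\le C$.

The key identity is $m(\rho)=0$. It implies that, for $j\ge1$, the only singularity of $m^j\xi$ in the open disc is a pole of order exactly $j$ at the origin. These functions are continuous up to the circle. So $m\xi,\dots,m^n\xi$ are linearly independent, and their Fourier coefficients of $z^{-i}$ vanish for $i>n$.

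For $i\ge1$, the coefficient of $z^{-i}$ in $\xi$ is
\[
k^{-5/2}(1-\rho^2)^{-2}\rho^{i-1}\ge\tfrac14k^{-1/2}\rho^{i-1}.
\]
The distance from $\xi$ to $\spn(m\xi,\dots,m^n\xi)$ is therefore at least $\rho^n/6\ge4^{-n/k}/6$.

Apply Gram--Schmidt to $m\xi,\dots,m^n\xi,\xi$, in this order, to obtain $e_1,\dots,e_{n+1}$. Let $A$ be the compression of multiplication by $\re m$ to their span. Then $I\preceq A\preceq5k^\gamma I$ and $\|A\xi\|\le C$, and $\xi_{n+1}$ is the distance just estimated.

If $j<n$ and $v\in\spn(\xi,e_1,\dots,e_j)$, then $mv\in\spn(e_1,\dots,e_{j+1})$ and
\[
\|mv-Av\|\le\|(\im m)v\|\le\sin\varphi\,\|mv\| .
\]
By Lemma~\ref{l:rescale}, a multiple of $mv$ lies within $\sin\varphi\,\|Av\|$ of $Av$. This proves \eqref{e:chain} for $j<n$, and the case $j=n$ is trivial. Finally, rescale $\xi$ so that $\xi_{n+1}=3$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lower}}
Let $k=\lceil2(L/\mu)^\beta\rceil\ge2$. Choose $\varphi<\theta$ so close to $\theta$ that $\gamma=2-2\varphi/\pi$ satisfies $k^\gamma\le2k^{1/\beta}\le32L/\mu$. Take $A$ and $\xi$ from Lemma~\ref{l:block} with $n=k$. Write $b=A\xi$ and $e=e_{k+1}$. Then $3\le\|\xi\|\le\|b\|\le B$ for an absolute constant $B$.

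Fix two smooth nondecreasing functions $\Psi$ and $\Phi$. The function $\Psi$ equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The function $\Phi$ is nonnegative, and $\Phi'$ is compactly supported, at most $1$, and equal to $1$ on $[-3B^2,3B^2]$.

For $u=(u^1,\dots,u^T)\in(\R^{k+1})^T$, put $s_t=\ip e{u^t}$ and $s_0=1$, and define
\[
F(u)=\sum_{t=1}^T\Bigl[\tfrac12\ip{u^t}{Au^t}-\Psi(s_{t-1})\,\Phi(\ip b{u^t})\Bigr].
\]
Block $t$ of the gradient is
\[
\nabla_tF=Au^t-p_tb-p_t'e,
\]
where
\[
p_t=\Psi(s_{t-1})\Phi'(\ip b{u^t})\in[0,1],\qquad p_t'=\Psi'(s_t)\Phi(\ip b{u^{t+1}})\ge0,
\]
with $p_T'=0$.

\paragraph{Chain property.}
Suppose $u$ is supported on the blocks before $t$ and on the first $j\le k$ coordinates of block $t$. Then $s_t=0$. All later blocks of the gradient vanish, and $\nabla_tF=A(u^t-p_t\xi)$. By \eqref{e:chain}, $F$ is a $\varphi$-chain.

\paragraph{Large gradient.}
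Suppose $s_T<1$, and let $t$ be the first index with $s_t<1$. Assume that $\|\nabla_tF\|\le1$. From $u^t=p_t\xi+p_t'A^{-1}e+A^{-1}\nabla_tF$ we get
\[
1>s_t\ge3p_t+p_t'\ip e{A^{-1}e}-1 .
\]
By Cauchy--Schwarz, $\ip e{A^{-1}e}\ge\ip e\xi^2/\ip\xi{A\xi}\ge9/B^2$. Hence $p_t<2/3$ and $p_t'\le2B^2/9$. It follows that
\[
|\ip b{u^t}|=|p_t\ip b\xi+3p_t'+\ip\xi{\nabla_tF}|\le3B^2 .
\]
Since $s_{t-1}\ge1$, this forces $p_t=1$, a contradiction. Thus $\|\nabla F(u)\|>1$ whenever $s_T<1$.

\paragraph{Smoothness and scaling.}
The nonquadratic part of $F$ has a bounded gradient, and $A\succeq I$. So Lemma~\ref{l:rotate} applies with $N=T(k+1)$.

Each nonquadratic term depends on two adjacent blocks through linear forms of norm at most $B$. The second and third derivatives of their sum are therefore bounded by an absolute constant. Consequently $f_U$ has a $Ck^\gamma$-Lipschitz gradient, $H_\nu(f_U)\le C$, and $f_U(0)-\inf f_U\le CT$.

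Set $f(x)=\eps r f_U(x/r)$ with $r=C'\eps/\mu$. For a large absolute constant $C'$, the gradient of $f$ has Lipschitz constant $Ck^\gamma\eps/r\le L$, and $H_\nu(f)\le C\eps r^{-1-\nu}\le H$. The initial gap is at most $\Delta$ for $T=\lfloor c'\Delta\mu/\eps^2\rfloor\ge1$, with $c'$ a small absolute constant.

A point $x$ is $\eps$-stationary for $f$ exactly when $\|\nabla f_U(x/r)\|\le1$. Lemma~\ref{l:rotate} shows that $T(k+1)>c\Delta\mu\eps^{-2}(L/\mu)^\beta$ calls are necessary. \qed

\section{Strongly convex functions}
Now let $f$ be $\sigma$-strongly convex with $L$-Lipschitz gradient, and let $\kappa=L/\sigma$. No second derivative is assumed. The goal in this section is $\|\nabla f(x)\|\le\eps\|\nabla f(x_{\rm init})\|$.

\subsection{Quadratics}
\begin{corollary}\label{c:quad}
For sufficiently large $\kappa$ and $1/\eps$, the dimension-free complexity of strongly convex quadratics under Assumption~\ref{a:oracle} lies between
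\[
c\,\kappa^\beta\log\eps^{-1}\qquad\text{and}\qquad C\kappa^\beta(\log\kappa)^9\log\eps^{-1}.
\]
\end{corollary}
\begin{proof}
For the lower bound, apply Lemmas~\ref{l:rotate} and \ref{l:block} to $F(u)=\frac12\ip{u-\xi}{A(u-\xi)}$. Take $k=\lfloor(\kappa/10)^\beta\rfloor$, take $\varphi$ close to $\theta$, and let $n$ be the largest integer with $C4^{n/k}\le1/\eps$. Then $\|\nabla F(0)\|\le1/\eps$, while $\|\nabla F(u)\|\ge|u_{n+1}-3|$.

For the upper bound, run one complete stage \eqref{e:update} from $y_0=0$, with the smallest $k$ such that $\lambda_k\le\sigma/P$. In \eqref{e:end} we have $b=\nabla f(x)$, $\zeta=0$, $E=\|b\|$ and $D\le\|b\|/P$. So the stage halves the gradient norm. It costs at most $C(P^2\kappa)^{1/\gamma}\log P$ calls. Take $\eta=1/\log\kappa$ and repeat.
\end{proof}

\subsection{General strongly convex functions}
Here the method is the undamped recursion
\begin{equation}\label{e:pure}
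x_i=x_0-\frac1\ell\sum_{j=1}^ia_jg_{i-j},\qquad0\le i<N,
\end{equation}
restarted from the iterate with the smallest $\|g_i\|$. It uses no function values.

\begin{theorem}\label{t:convex}
Fix $1<\gamma<\frac32-\frac\theta\pi$. There is $\delta\in(0,1)$, depending only on $\gamma$ and $\theta$, such that \eqref{e:pure} with $\ell=L/\delta$ and $N=\lceil\delta^{-2}(\kappa/\delta^2)^{1/\gamma}\rceil$ satisfies
\[
\min_{i<N}\|g_i\|\le\tfrac14\|\nabla f(x_0)\| .
\]
Each restart therefore halves the gradient norm, and $O(\kappa^{1/\gamma}\log\eps^{-1})$ calls suffice.
\end{theorem}
\begin{proof}
Constants in this proof may also depend on $\gamma$. Let $b=\nabla f(x_0)$, $y_i=x_i-x_0$ and $u_i=\nabla f(x_i)-b$. For the analysis, continue \eqref{e:pure} forever with $g_i:=u_i$ for $i\ge N$, and let $y$, $u$ and $g$ vanish at negative indices. Then
\[
g=u+d,\qquad d=b\mathbf 1+e,
\]
where $\mathbf 1$ is the indicator of $[0,N)$, the sequence $e$ is supported there, and $\|e_i\|\le\alpha\|g_i\|$. The recursion reads
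\begin{equation}\label{e:gen}
\hat g-\ell\hat y=(1-z)^{-\gamma}\hat g .
\end{equation}

For any $L'\ge L$, smoothness and convexity give
\[
f(x_j)\ge f(x_i)+\ip{\nabla f(x_i)}{x_j-x_i}+\tfrac1{2L'}\|u_i-u_j\|^2 .
\]
Put $p_i=y_i-u_i/L'$ and $\psi_i=f(x_i)-f(x_0)-\ip b{y_i}-\|u_i\|^2/(2L')$. The inequality rearranges to
\begin{equation}\label{e:interp}
\ip{u_i}{p_i-p_j}\ge\psi_i-\psi_j,\qquad\text{where}\quad0\le\psi_i\le\tfrac L2\|y_i\|^2 .
\end{equation}

\emph{Step 1: the sequences are square-summable.}
Take $L'=\ell$, so that $\ell\hat p=\hat d-(1-z)^{-\gamma}\hat g$. Let $Q$ be convolution with $(1-z)^{1-\gamma}$. Summing \eqref{e:interp} with $j=i-1$ gives
\[
\sum_{i\le n}\ip{g_i}{(Qg)_i}\le\sum_{i\le n}\bigl[\ip{d_i}{(Qg)_i}+\ip{u_i}{d_i-d_{i-1}}\bigr].
\]
The right-hand side is constant for $n\ge N$. Since $\gamma<3/2$, we have $\re(1-z)^{1-\gamma}\ge1/2$ in the open disc. Apply Parseval's identity to $(1-\rho z)^{1-\gamma}$ and to $g$ truncated at $n$, and let $\rho\uparrow1$. This shows that the left-hand side is at least $\frac12\sum_{i\le n}\|g_i\|^2$.

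So $g$ and $u$ are square-summable, and so is $y$, because $\|y_i\|\le\|u_i\|/\sigma$. From now on, norms and inner products of sequences are sums over $\mathbb Z$.

\emph{Step 2: a multiplier of modulus one.}
Let $\overline M(z)=M(1/z)$ act by convolution. By Lemma~\ref{l:symbol}(c), it is a nonnegative combination of operators of the form identity minus a shift. Summing \eqref{e:interp} with $L'=L$ over each shift gives
\[
\ip u{\overline My}\ge L^{-1}\ip u{\overline Mu}.
\]
By Lemma~\ref{l:symbol}(b), the symbol $W=\overline M/(1-z)^\gamma$ equals $e^{\mathrm i(\gamma-1)(\pi-\omega)}$. Thus
\[
|W|=1,\qquad\re W\ge s:=\cos((\gamma-1)\pi)>\alpha .
\]
The same lemma gives $\re\overline M\ge c|M|$ and $|M|\le4$. By \eqref{e:gen}, $Wg=\overline M(g-\ell y)$. Completing the square at each frequency yields
\[
\ip u{Wg}\le\ip u{\overline Mg}-\delta^{-1}\ip u{\overline Mu}\le C\delta\|g\|^2 .
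\]
Since $g=u+e+b\mathbf 1$, we conclude that
\begin{equation}\label{e:gain}
s\|g\|^2\le\ip g{Wg}\le(C\delta+\alpha)\|g\|^2+\ip{b\mathbf 1}{Wg}.
\end{equation}

\emph{Step 3: the constant input.}
Put $X=\sqrt N\|b\|$ and $\omega_1=(\delta\sigma/\ell)^{1/\gamma}$, so that $N\ge1/(\delta^2\omega_1)$. We split the last term of \eqref{e:gain} by frequency.

On $|1-z|>\omega_1$, use $|\hat{\mathbf 1}|\le2/|1-z|$. This part of $b\mathbf 1$ has norm at most $C\|b\|/\sqrt{\omega_1}\le C\delta X$.

On $|1-z|\le\omega_1$, use \eqref{e:gen}. This part of $g$ has norm at most
\[
\omega_1^\gamma(\|g\|+\ell\|y\|)\le\delta(\|g\|+\|u\|)\le\delta(3\|g\|+X).
\]
Hence \eqref{e:gain} gives $(s-\alpha)\|g\|^2\le C\delta(\|g\|^2+X^2)$. For small $\delta$ this implies $\|g\|\le X/4$, which proves the claim.
\end{proof}

We have not determined the optimal exponent for nonquadratic strongly convex functions. Corollary~\ref{c:quad} and Theorem~\ref{t:convex} place it between $\beta$ and $2\pi/(3\pi-2\theta)$. We also do not know whether the logarithms in Theorem~\ref{t:upper} are necessary.

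\appendix
\section{Omitted proof}\label{app}
\begin{proof}[Proof of Lemma~\ref{l:rotate}]
Write $u=U^\top x$, and let $w_1,\dots,w_N$ be the columns of $U$. Then
\[
\nabla f_U(x)=x+U(\nabla F(u)-u),\qquad\|\nabla f_U(x)\|^2=\|\nabla F(u)\|^2+\|x\|^2-\|u\|^2 .
\]
The oracle returns $f_U(x)$ and $x+U(\nabla F(u)-u)_{\le n}$, where $n$ is the smallest index with
\[
\|(\nabla F(u)-u)_{>n}\|\le\sin\theta\,\|\nabla f_U(x)\| .
\]
This oracle satisfies Assumption~\ref{a:oracle}. Its answer is determined by $x$, $u$ and $w_1,\dots,w_n$.

We claim that there is $\tau\in(0,1)$, independent of $d$, such that for $1\le i\le N$,
\begin{equation}\label{e:small}
\|u_{\ge i}\|\le\tau\|x\|\quad\Longrightarrow\quad\|\nabla f_U(x)\|>1\ \text{ and }\ n\le i .
\end{equation}
By hypothesis, $\|x\|\le2\|\nabla f_U(x)\|+\Gamma$ for some $\Gamma\ge0$. Take $\tau<1/(2+\Gamma)$. If $\|\nabla f_U(x)\|\le1$, then $|u_N|<1$, which contradicts the hypothesis on $F$. Hence $\|\nabla f_U(x)\|>1$ and $\|x\|\le(2+\Gamma)\|\nabla f_U(x)\|$.

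Let $L_F$ be the Lipschitz constant of $\nabla F$. The chain property at $u_{<i}$ gives
\[
\|(\nabla F(u)-u)_{>i}\|\le\sin\varphi\,\|\nabla F(u)\|+(2L_F+1)\tau\|x\|\le\sin\theta\,\|\nabla f_U(x)\|
\]
for small $\tau$. This proves \eqref{e:small}.

Now draw $U$ uniformly and fix the random seed of the algorithm. Count its output as a query, and pad the queries to $x_1,\dots,x_N$. We simulate the run as follows. At step $i$, let $V_i=\spn\{q_j,w_j:j<i\}$, and choose from the history a unit vector $q_i\perp V_i$ with $x_i\in V_i+\R q_i$. Reveal $U^\top q_i$ and $w_i$. The revealed data determine $U^\top x_i$. Answer as the oracle does, but with $\min\{n,i\}$ in place of $n$.

Given the history before step $i$, the law of $U$ is invariant under orthogonal maps that fix $V_i$ pointwise. This follows by induction, since the data revealed at step $i$ are invariant under the maps that fix $V_{i+1}$. Hence $\mathbb E\|U^\top q_i\|^2\le N/(d-2N)$. For large $d$, Markov's inequality shows that $Q=(q_1,\dots,q_N)$ satisfies $\|U^\top Q\|\le\tau/2$ with probability at least $9/10$.

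On this event, write $x_i=Qa+Ua'$ with $a'_{\ge i}=0$. The columns of $Q$ are orthonormal, so $\|x_i\|\ge\|(I-UU^\top)Qa\|\ge\|a\|/2$. Therefore
\[
\|(U^\top x_i)_{\ge i}\|\le\|U^\top Qa\|\le\tau\|x_i\| .
\]
By \eqref{e:small}, the simulation coincides with the true run, and $\|\nabla f_U(x_i)\|>1$ for every $i$. Averaging over the seed and then fixing a suitable $U$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bode} H.~W. Bode. \emph{Network Analysis and Feedback Amplifier Design}. Van Nostrand, 1945.
\bibitem{CDHS17} Y.~Carmon, J.~C. Duchi, O.~Hinder, A.~Sidford. ``Convex until proven guilty'': dimension-free acceleration of gradient descent on non-convex functions. \emph{ICML}, 2017.
\bibitem{CDHS1} Y.~Carmon, J.~C. Duchi, O.~Hinder, A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.}, 184, 2020.
\bibitem{CDHS2} Y.~Carmon, J.~C. Duchi, O.~Hinder, A.~Sidford. Lower bounds for finding stationary points II: first-order methods. \emph{Math. Program.}, 185, 2021.
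\bibitem{Carter} R.~G. Carter. On the global convergence of trust region algorithms using inexact gradient information. \emph{SIAM J. Numer. Anal.}, 28, 1991.
\bibitem{Cyrus} S.~Cyrus, B.~Hu, B.~Van Scoy, L.~Lessard. A robust accelerated optimization algorithm for strongly convex functions. \emph{American Control Conference}, 2018.
\bibitem{dKGT} E.~de Klerk, F.~Glineur, A.~B. Taylor. On the worst-case complexity of the gradient method with exact line search for smooth strongly convex functions. \emph{Optim. Lett.}, 11, 2017.
\bibitem{DGN} O.~Devolder, F.~Glineur, Yu.~Nesterov. First-order methods of smooth convex optimization with inexact oracle. \emph{Math. Program.}, 146, 2014.
\bibitem{DTT} T.~A. Driscoll, K.-C. Toh, L.~N. Trefethen. From potential theory to matrix iterations in six steps. \emph{SIAM Rev.}, 40, 1998.
\bibitem{Gannot} O.~Gannot. A frequency-domain analysis of inexact gradient methods. \emph{Math. Program.}, 194, 2022.
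\bibitem{Kornilov} N.~Kornilov et al. Intermediate gradient methods with relative inexactness. arXiv:2310.00506, 2023.
\bibitem{LRP} L.~Lessard, B.~Recht, A.~Packard. Analysis and design of optimization algorithms via integral quadratic constraints. \emph{SIAM J. Optim.}, 26, 2016.
\bibitem{LL} H.~Li, Z.~Lin. Restarted nonconvex accelerated gradient descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. \emph{J. Mach. Learn. Res.}, 24(157), 2023.
\bibitem{MT} N.~Marumo, A.~Takeda. Universal heavy-ball method for nonconvex optimization under H\"older continuous Hessians. arXiv:2303.01073, 2023.
\bibitem{Polyak} B.~T. Polyak. \emph{Introduction to Optimization}. Optimization Software, 1987.
\bibitem{WS} B.~Woodworth, N.~Srebro. Lower bound for randomized first order convex optimization. arXiv:1709.03594, 2017.
\bibitem{Yarotsky} D.~Yarotsky. Corner gradient descent. arXiv preprint, 2025.
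\bibitem{ZF} G.~Zames, P.~L. Falb. Stability conditions for systems with monotone and slope-restricted nonlinearities. \emph{SIAM J. Control}, 6, 1968.
\bibitem{ZhangEtAl} H.~Zhang, W.~Wu, C.~Zhang, Y.~Li, C.~Zheng, C.~Fang, H.~Li, Z.~Lin. Matching lower bounds for randomized first-order methods in Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245, 2026.
\bibitem{ZH} Y.~Zhang, B.~Hofmann. On fractional asymptotical regularization of linear ill-posed problems in Hilbert spaces. \emph{Fract. Calc. Appl. Anal.}, 22, 2019.
\bibitem{Zhou} D.~Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438, 2026.
\bibitem{ZSS} H.~Zhou, M.~Sugiyama, T.~Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791, 2026.
\end{thebibliography}

\end{document}
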